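\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\p}{\partial}

\begin{document}
\title{Blowup with arbitrarily small energy for the cubic half-wave equation in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the energy critical half-wave equation
\[
iu_t=Du-|u|^2u,\qquad x\in\R^2 .
\]
We first construct nondegenerate traveling waves with speed close to one, and we find their limiting profile explicitly. Their energy tends to zero in this limit. We then prove that a small regular radiation can make each of them collapse in finite time. Hence, for every $s$, there are data in $H^s(\R^2)$ with arbitrarily small $H^{1/2}$ norm whose solutions blow up in finite time.
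\end{abstract}

\section{Introduction}
This paper is concerned with the Cauchy problem
\begin{equation}\label{HW}
\begin{cases}
i\p_tu=Du-|u|^2u,\\
u(t_0,x)=u_0(x),\quad x\in\R^2,
\end{cases}
\end{equation}
where $D=\sqrt{-\Delta}$. For $s>1$ the space $H^s(\R^2)$ is an algebra, so each $u_0\in H^s$ generates a unique local solution. The flow conserves
\begin{align*}
\text{Mass}\quad M(u)&=\int|u|^2,\\
\text{Momentum}\quad P(u)&=\int\bar u\,(-i\nabla u),\\
\text{Energy}\quad E(u)&=\frac12\int|D^{1/2}u|^2-\frac14\int|u|^4 .
\end{align*}
It commutes with translations, rotations, reflections, changes of phase, and the scaling $u\mapsto\lambda^{-1/2}u(t/\lambda,x/\lambda)$. The scaling preserves $E$ and the $\dot H^{1/2}$ norm, so \eqref{HW} is energy critical. By the embedding $\dot H^{1/2}\subset L^4$, a solution that starts small in $H^{1/2}$ stays small as long as it exists.

For the energy critical wave equation, small energy implies global regularity, and the threshold for blowup is set by the ground state \cite{KM}. Ground states play a similar role for the mass critical half-wave equation. Blowup at the ground state mass was obtained by Krieger, Lenzmann and Rapha\"el \cite{KLR} on the line and by Georgiev and Li \cite{GL} in the plane. Blowup slightly above that mass, on the line, was proved in \cite{Park,KKP}.

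However, half-wave equations also have traveling waves of arbitrarily small critical norm \cite{KLR,BGLV,GL}, so small solutions need not disperse. On the line such waves can transfer energy to high frequencies \cite{GLPR}, and cascades in infinite time were recently constructed by Chen on the line and on the circle \cite{C1,C2}. Small solutions of these one-dimensional cubic equations nevertheless remain regular for all time. This leaves the question whether smallness of the critical norm prevents singularities in higher dimensions. For \eqref{HW} we show that it does not. We obtain the following two results.

1) \textbf{Traveling waves near the speed of light.} Let $\rho$ be the solution of
\[
\rho''=\frac1{2\rho^2},\qquad\rho(0)=1,\quad\rho'(0)=0,
\]
and put
\[
Q_0(x)=\frac{\sqrt2}{x_1+i\rho(x_2)} .
\]

\begin{thm}\label{thm1}
There is $v_*<1$ such that, for every $v\in(v_*,1)$, equation \eqref{HW} has a traveling wave $W_v(x_1-vt,x_2)$ with $W_v\in\dot H^{1/2}(\R^2)$. With $\epsilon=\sqrt{2(1-v)}$, we have as $v\to1$
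\[
\|W_v\|_{\dot H^{1/2}}^2=(2\pi+o(1))\epsilon,\qquad
\frac{W_v(x_1,x_2/\epsilon)}{\sqrt{1-v}}\to Q_0\ \text{ in }\dot H^{1/2}.
\]
Moreover, $W_v$ is even in $x_2$ and is nondegenerate in this class, in the sense of \eqref{coer} below.
\end{thm}

The existence of small traveling waves goes back to \cite{BGLV}. What is new here is the explicit limit and the nondegeneracy.

2) \textbf{Blowup with small energy.} Our main result is that these waves can collapse.

\begin{thm}[Collapse of a traveling wave]\label{thm2}
Let $v\in(v_*,1)$, $s\ge2$ and $\delta>0$. For every sufficiently large integer $\nu$ there exist $t_0<0$, a function $u^*$ with $\|u^*\|_{H^s}\le\delta$, and a solution $u\in C([t_0,0);H^s(\R^2))$ of \eqref{HW} with the following properties. As $t\to0^-$, we have $u(t)\to u^*$ in $L^2$ and
\[
u(t,x)-\frac{e^{i\gamma(t)}}{\lambda(t)^{1/2}}W_v\Big(\frac{x-x(t)}{\lambda(t)}\Big)\to u^*\quad\text{in }\dot H^{1/2}(\R^2),
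\]
where $x(t)=(vt+O(|t|^\nu),0)$ and, with constants independent of $t$,
\[
\lambda(t)\sim\frac{|t|^{2\nu}}{\log^2|t|},\qquad\|u(t)\|_{L^\infty}\sim\frac{|\log|t||}{|t|^{\nu}} .
\]
\end{thm}

\begin{cor}\label{cor}
For all $s\ge2$ and $\eta>0$ there is $u_0\in H^s(\R^2)$ with $\|u_0\|_{H^{1/2}}<\eta$ whose solution blows up in $L^\infty$ in finite time. The same is true with the smallness condition replaced by $\|u_0\|_{\dot H^{1/2}}+\|u_0\|_{\dot H^s}<\eta$.
\end{cor}

Thus \eqref{HW} has neither a minimal mass nor a minimal energy for blowup. To our knowledge, this is the first finite-time singularity for a half-wave equation with arbitrarily small critical norm.

The result has three limitations. The data have arbitrary but finite regularity. We do not make them small in $L^2$ and in $\dot H^s$ simultaneously. Finally, the theorem does not apply to the nonlinearity $|u|u$ of \cite{GL}. There the $H^{1/2}$ bound below the ground state mass rules out the collapse of a fixed traveling wave, and we do not decide whether small solutions stay regular.

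We now describe the proof. Write $z=\lambda^{1/2}e^{i\gamma}$. Since $W_v$ decays only like $|x|^{-1}$, the concentrated wave acts at large distances as a point source of strength proportional to $z$. If $b(t)$ is the value of the radiation at its center, then to leading order $\dot z\log(1/\lambda)$ is a constant multiple of $b$. This law drives $z$ to zero in finite time. A solution built in the energy space alone would not give Corollary \ref{cor}, because no local theory propagates regularity from that space. We therefore construct an approximate solution accurate to any power of $\lambda$, and we prove a backward linear estimate which loses only a fixed power.

Several ingredients have precedents. The limit $v\to1$ was analyzed on the line in \cite{GLPR}. The last term of our identity \eqref{bogo} is the deficit in the sharp inequality for the cubic Szeg\H{o} equation \cite{GG,Po}. Integration backwards from the singular time goes back to Merle \cite{M}, and high order profiles for energy critical bubbling to Krieger, Schlag and Tataru \cite{KST}. Bubbling driven by a prescribed radiation was studied for wave maps by Jendrej, Lawrie and Rodriguez \cite{JLR}. A nonlocal law for a complex scale parameter appears in the work of D\'avila, del Pino and Wei \cite{DPW}.

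Section 2 contains the proof of Theorem \ref{thm1}. The approximate solution is built in Section 3. Sections 4 and 5 give the modulation and energy estimates for the linearized flow, and Section 6 combines them into a backward bound. Theorem \ref{thm2} is proved in Section 7. Two technical estimates are placed in the Appendices.

\medskip\noindent\textbf{Notations}\\
- $(g,h)=\Re\int\bar gh$ for functions, and $(\zeta,\zeta')=\Re\,\bar\zeta\zeta'$ for complex numbers.\\
- $\|\cdot\|$, $\|\cdot\|_*$, $\|\cdot\|_p$ are the norms of $\dot H^{1/2}$, $\dot H^{-1/2}$, $L^p$. We freely use $\dot H^{1/2}\subset L^4$ and $L^{4/3}\subset\dot H^{-1/2}$.\\
- $\cH=\dot H^{1/2}\cap\dot H^1$ and $\cH^*=\dot H^{-1/2}+\dot H^{-1}$.\\
- $f(u)=|u|^2u$, $f'(u)h=2|u|^2h+u^2\bar h$, $\Lambda=\frac12+x\cdot\nabla$, and $\delta_0$ is the Dirac mass.\\
- $\chi$ is a smooth radial cutoff, equal to $1$ on $|x|\le1$ and to $0$ on $|x|\ge2$. The multiplier $P_N$ has symbol $\chi(\xi/N)$.\\
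- All profiles, solutions and perturbations are even in $x_2$.

\section{Proof of Theorem \ref{thm1}}
Let $A=D+iv\p_1$, with symbol $a(\xi)=|\xi|-v\xi_1$. We have to solve $AW_v=f(W_v)$. Put $W_v(x)=\sqrt{1-v}\,Q_\epsilon(x_1,\epsilon x_2)$. The equation becomes $Q_\epsilon=T_\epsilon^2f(Q_\epsilon)$, where $T_\epsilon$ has symbol $a_\epsilon^{-1/2}$ and
\[
a_\epsilon(\xi)=\xi_1+\frac2{\epsilon^2}\Big(\sqrt{\xi_1^2+\epsilon^2\xi_2^2}-\xi_1\Big).
\]
As $\epsilon\downarrow0$, the function $|\xi|/a_\epsilon$ decreases to $|\xi|/a_0:=\max(\xi_1,0)/|\xi|$. By Dini's theorem on the unit circle, the convergence is uniform. Therefore
\begin{equation}\label{Tconv}
T_\epsilon\to T_0\quad\text{in operator norm from }L^2\text{ to }\dot H^{1/2}.
\end{equation}

\textbf{Step 1. A sum of squares.} Let $X=T_0L^2$. Its elements have frequencies in $\{\xi_1\ge0\}$. With $D_1=-i\p_1$, the squared norm of $X$ is $\mathsf P+\mathsf K$, where $\mathsf P=\|D_1^{1/2}u\|_2^2$ and $\mathsf K=\|D_1^{-1/2}\p_2u\|_2^2$. Define functions of $x_2$ by
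\[
\mathsf m=\int|u|^2dx_1,\qquad\mathsf p=\int|D_1^{1/2}u|^2dx_1,\qquad\sigma_u=\frac1{2\pi}\int_0^{x_2}\mathsf p .
\]
Let $\tilde u(\xi)=\tilde u(\xi,x_2)$ be the Fourier transform in $x_1$. We claim that
\begin{multline}\label{bogo}
\mathcal D(u):=\mathsf K-\frac12\|u\|_4^4+\frac{\mathsf P^3}{48\pi^2}
=\big\|D_1^{-1/2}(\p_2u+\sigma_uD_1u)\big\|_2^2\\
+\frac1{16\pi^3}\int_\R\int_{\R_+^3}\big|\tilde u(\xi+\xi')\tilde u(\xi'')-\tilde u(\xi+\xi'')\tilde u(\xi')\big|^2d\xi\,d\xi'd\xi''dx_2 .
\end{multline}
Since $\sup\mathsf m\le\mathsf P+\mathsf K$, both sides are continuous on $X$. So we may assume $\hat u\in C_c^\infty(\{\xi_1>0\})$. The first square equals
\[
\mathsf K+\int\sigma_u\mathsf m'+\int\sigma_u^2\,\mathsf p=\mathsf K-\frac1{2\pi}\int\mathsf m\mathsf p+\frac{\mathsf P^3}{48\pi^2}.
\]
For fixed $x_2$, Plancherel's theorem gives
\begin{align*}
\frac12\int|u|^4dx_1&=\frac1{8\pi^3}\int_0^\infty\Big|\int_0^\infty\tilde u(\xi+\xi')\overline{\tilde u(\xi')}\,d\xi'\Big|^2d\xi,\\
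\frac{\mathsf m\mathsf p}{2\pi}&=\frac1{8\pi^3}\int_0^\infty\|\tilde u(\xi+\cdot)\|_{L^2(\R_+)}^2\|\tilde u\|_{L^2(\R_+)}^2\,d\xi .
\end{align*}
Lagrange's identity now yields \eqref{bogo}.

We have $\rho'^2=1-1/\rho$, hence $\rho\sim\langle x_2\rangle$ and $|\rho^{(j)}|\lesssim\rho^{1-j}$. Also $\tilde Q_0=c_*e^{-\rho\xi}$ for $\xi>0$, where $c_*=-2\sqrt2\pi i$. It follows that $Q_0\in X$, and that $Q_0$ stays in $X$ under repeated application of $\Lambda$, $\p_1$ and $x_2\p_2$. For $u=Q_0$ we find $\mathsf p=\pi/\rho^2$, $\sigma_u=\rho'$ and $\mathsf P=4\pi$. Both squares in \eqref{bogo} vanish. Thus $Q_0$ minimizes $\mathcal D$, and the Euler--Lagrange equation is $Q_0=T_0^2f(Q_0)$.

\textbf{Step 2. Nondegeneracy of $Q_0$.} The coefficient of $\tau^2$ in $\mathcal D(Q_0+\tau w)$ is the nonnegative form
\begin{equation}\label{hess}
\mathsf P(w)+\mathsf K(w)-(f'(Q_0)w,w)+\tfrac1\pi(D_1Q_0,w)^2 .
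\end{equation}
If it vanishes at $w$, then the linearizations of both squared expressions in \eqref{bogo} vanish. Write $\tilde w=e^{-\rho\xi}c(\xi,x_2)$. The second expression gives
\[
c(\xi+\xi')-c(\xi')=c(\xi+\xi'')-c(\xi'')\quad\text{a.e.},
\]
so that $c=c_0(x_2)+c_1(x_2)\xi$. The first one gives the linear system
\[
c_0'=0,\qquad c_1'=-c_*\sigma_1,\qquad\sigma_1'=\frac1\pi\Re\int\overline{D_1Q_0}\,w\,dx_1,\qquad\sigma_1(0)=0 .
\]
Hence $w$ is determined by $(c_0(0),c_1(0))\in\C^2$, and the null space of \eqref{hess} has real dimension at most four.

This null space contains $iQ_0$, $\Lambda Q_0$ and $\p_1Q_0$, which are orthogonal to $D_1Q_0$. The map $u\mapsto\mu u(x_1,\mu x_2)$ multiplies $\mathcal D$ by $\mu^3$ and $\mathsf P$ by $\mu$. Its generator gives a fourth null vector $w_*$, with $(D_1Q_0,w_*)\ne0$.

Now set $I_\epsilon(\phi)=\frac12\|\phi\|_2^2-\frac14\|T_\epsilon\phi\|_4^4$ on $L^2$. Let $\phi_0=T_0f(Q_0)$ and $\pi_0=T_0D_1Q_0$. Then $I_0'(\phi_0)=0$, and $H_0=I_0''(\phi_0)$ is a compact perturbation of the identity. The existence of $w_*$ shows that $\pi_0$ lies in the range of $H_0$, so $\ker H_0\perp\pi_0$. Consequently $\ker H_0$ is exactly the tangent space at $\phi_0$ to its orbit under phase changes, dilations and $x_1$-translations. Moreover, $H_0+\frac1\pi\pi_0\otimes\pi_0\ge0$, and $H_0+\pi_0\otimes\pi_0$ is coercive on $(\ker H_0)^\perp$.

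\textbf{Step 3. Perturbation.} We use a variational Lyapunov--Schmidt reduction. The three-dimensional group above acts unitarily on $L^2$ and preserves every $I_\epsilon$. The orbit of $\phi_0$ is smooth, and by \eqref{Tconv} we have $I_\epsilon\to I_0$ with all derivatives on bounded sets.

For $\phi$ on the orbit and $\epsilon$ small, the implicit function theorem gives a unique small normal vector $\phi^\perp$ such that $I_\epsilon'(\phi+\phi^\perp)$ is tangent to the orbit at $\phi$. The map $\phi\mapsto\phi^\perp$ is smooth and tends to zero in $C^1_{loc}$. By uniqueness it commutes with the group. Its graph is therefore a smooth orbit, on which $I_\epsilon$ is constant. On this graph, $I_\epsilon'$ is orthogonal to the tangent space and belongs to a nearby subspace of the same dimension. So it vanishes.

Put $Q_\epsilon=T_\epsilon(\phi_0+\phi_0^\perp)$. Then $Q_\epsilon=T_\epsilon^2f(Q_\epsilon)$ and $Q_\epsilon\to Q_0$ in $\dot H^{1/2}$. Since the new orbit is smooth, $\Lambda^jQ_\epsilon\in\dot H^{1/2}$ for all $j$. Furthermore
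\[
\|W_v\|^2=\frac{\epsilon}{2}\int\sqrt{\xi_1^2+\epsilon^2\xi_2^2}\,|\hat Q_\epsilon|^2\frac{d\xi}{4\pi^2}=\frac\epsilon2(4\pi+o(1)).
\]
The Hessians, the tangent spaces and the vectors $T_\epsilon D_1Q_\epsilon$ converge, so the coercivity of Step 2 persists. With $L=A-f'(W_v)$, it reads
\begin{equation}\label{coer}
(Lh,h)\ge c\|h\|^2-C(i\p_1W_v,h)^2
\end{equation}
whenever $(h,Ak)=0$ for $k=iW_v,\Lambda W_v,\p_1W_v$. Here $c,C>0$ depend on $v$. This proves Theorem \ref{thm1}.\qed

\medskip
In Appendix A we show, after increasing $v_*$ if necessary, that
\begin{equation}\label{decay}
|\p^\alpha\Lambda^jW_v|\lesssim\langle x\rangle^{-1},\qquad|\nabla\p^\alpha\Lambda^jW_v|\lesssim\langle x\rangle^{-2},\qquad\int f(W_v)\neq0 .
\end{equation}

\section{Approximate Blowup Profile}
From now on $v$ is fixed and $\delta$ is small in terms of $v$. We work in the frame moving with velocity $(v,0)$, where the equation is $iu_t=Au-f(u)$. All objects depend on a large integer $\nu$, and we put
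\[
\ell=\ell(t)=|t|^{2\nu},\qquad\beta=\nu/|t| .
\]

\noindent\textbf{Conventions.} Every estimate is asserted for $\nu$ large, and for $t<0$ close to $0$ depending on $\nu$. Constants in $\lesssim$ and $O(\cdot)$ are independent of $\nu$, unless they carry a subscript $\nu$.

We write $X\lessapprox Y$ if $X\le|t|^{-C}Y$ with $C$ independent of $\nu$. For a normed space $E$, we write $F=\cO_E(\ell^\mu)$ if
\[
\|(\ell\p_x)^\alpha\p_t^jF\|_E\lessapprox\ell^\mu\quad\text{for each }j,\alpha .
\]
The lower bound on $\nu$ may depend on $j,\alpha$. We write $\cO_*$ when $E=\dot H^{-1/2}$, and $\cO$ for scalars. Only finitely many estimates are used in the end, and $\nu$ is chosen last. Thus a loss $|t|^{-C}$ is always smaller than any prescribed positive power of $1/\ell$.

\subsection{The family of bubbles}
By \eqref{decay}, we may rescale $W_v$ and change its phase to obtain a profile $W$ with $\int f(W)=1$. For $z\in\C\setminus\{0\}$ let
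\[
\lambda=|z|^2,\qquad W_z=\frac z\lambda W\Big(\frac x\lambda\Big),\qquad L_z=A-f'(W_z),\qquad\omega=(\lambda^2+|x|^2)^{-1/2}.
\]
Let $K\zeta$ and $K'(\zeta,\zeta')$ be the first and second real differentials of $z\mapsto W_z$. The space $\mathcal K_z$ spanned by the $K\zeta$ and by $\p_1W_z$ is annihilated by $L_z$. Since $(i\p_1W_z,W_z)$ does not depend on $z$, we have
\begin{equation}\label{mom0}
(i\p_1W_z,K\zeta)=0,\qquad(i\p_1K\zeta,K\zeta')+(i\p_1W_z,K'(\zeta,\zeta'))=0 .
\end{equation}

The Fourier transform of $AW_z$ is $z\Phi(\lambda\xi)$, where $\Phi=\widehat{f(W)}$. By \eqref{decay}, each $(\xi\cdot\nabla)^j\Phi$ is rapidly decreasing and H\"older continuous of order $3/4$. Its value at $0$ is $1$ for $j=0$, and $0$ for $j\ge1$. For $1\le N\le1/\lambda$, put $K^<=P_NK$ and $K^>=K-K^<$. Then
\begin{gather}
|W_z|\lesssim\lambda^{1/2}\omega,\qquad|K|\lesssim\omega,\qquad|K'|\lesssim\lambda^{-1/2}\omega,\label{K1}\\
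\|K\|\lesssim\lambda^{-1/2},\qquad\|K'\|\lesssim\lambda^{-1},\qquad\|K'\|_*\lesssim1,\label{K2}\\
\|K^<\|\lesssim N^{1/2},\qquad\|K^<\|_\infty\lesssim N,\qquad\|K^>\|_*\lesssim N^{-1/2},\label{K3}\\
\|AW_z-z\delta_0\|_{H^{-2}}\lesssim\lambda^{5/4},\qquad\|AK\zeta-\zeta\delta_0\|_{H^{-2}}\lesssim\lambda^{3/4}|\zeta| .\label{K4}
\end{gather}
Each further derivative in $z$ costs a factor $|z|^{-1}$.

The real bilinear form $(iK\zeta,K^>\zeta')$ is antisymmetric. By scaling,
\begin{equation}\label{varkappa}
(iK\zeta,K^>\zeta')=\varkappa(\lambda N)\,(i\zeta,\zeta').
\end{equation}
Here $\varkappa(\mu)=\kappa\log(1/\mu)+O(1)$ with $\kappa=(2\pi)^{-2}\int_{S^1}a^{-2}$, and $(\mu\p_\mu)^j\varkappa=O(1)$ for $j\ge1$.

\subsection{The radiation}
Let $\vartheta$ be the polar angle of $\xi$, and define
\[
\widehat{u^*}(\xi)=c_\nu\cos(\nu\vartheta)\,|\xi|^{-\nu-1}\mathbf 1_{|\xi|\ge1},
\]
with $c_\nu>0$ chosen so that $\|u^*\|_{H^{\nu-1/4}}=\delta$. Let $B$ be the local solution of $iB_t=AB-f(B)$ with $B(0)=u^*$. Put $b(t)=B(t,0)$.

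\begin{lemma}\label{lem:B}
For fixed $j,k$ we have $\|\p_t^jB\|_{H^k}\lesssim\delta$ and
\[
|\p_{t,x}^kB|\lesssim_\nu(|t|+|x|)^{\nu-2-k}.
\]
Moreover, $b(t)=(b_0+o(1))|t|^{\nu-1}$ with $b_0\neq0$.
\end{lemma}
\begin{proof}
The first bound follows from the local theory. The datum changes sign under the rotation by $\pi/\nu$. By uniqueness, so does the solution in the original frame. No nonzero polynomial of degree less than $\nu$ has this symmetry. Since $H^{\nu-1/4}\subset C^{\nu-5/4}$, Taylor's formula at the origin gives the second bound.

The Duhamel term has the same symmetry and is $O_\nu(|t|)$ in $H^{\nu-1/4}$. It therefore contributes $O_\nu(|t|^{\nu-1/4})$ to $b$. The linear part of $b$ is a nonzero constant times
\[
|t|^{\nu-1}\int_{|t|}^\infty e^{ir}J_\nu(vr)r^{-\nu}dr .
\]
Since $v<1$, the integral over $(0,\infty)$ can be rotated to the imaginary axis. It equals $i\int_0^\infty e^{-r}I_\nu(vr)r^{-\nu}dr$, where $I_\nu>0$ is the modified Bessel function. So it is not zero.
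\end{proof}

Let $V=(1-\chi(x/4|t|))f'(B)$ be the part of the potential lying outside the light cone. By Lemma \ref{lem:B},
\begin{equation}\label{V}
|\p_{t,x}^kV|\lesssim_\nu\min(1,|x|)^\nu,\qquad f'(B)-V=\cO_{L^2\cap L^\infty}(\ell).
\end{equation}
Let $\cG F$ be the solution $q$ of $(A-V-i\p_t)q=F$ that vanishes at $t=0$. Let $\cG_0$ be the same operator without $V$, so that
\[
\cG_0F(t)=-i\int_t^0e^{-i(t-\tau)A}F(\tau)\,d\tau,\qquad\cG-\cG_0=\cG V\cG_0 .
\]
Put $\cR=\cG-A^{-1}$. For a scalar function $z(t)$, define
\[
\mathcal Tz(t)=[(\cG-\cG_0)(z\delta_0)](t,0).
\]

\begin{lemma}\label{lem:G}
Let $\mu>0$.
\begin{enumerate}
\item[(i)] If $F=\cO_{H^\sigma}(\ell^\mu)$, then $\cG F=\cO_{H^{\sigma+1}}(\ell^\mu)$. This remains true if only time derivatives are counted on both sides.
\item[(ii)] If $F=\cO_{\cH^*}(\ell^\mu)$, then $\cG F=\cO_{L^2}(\ell^\mu)$ and $\cR F=\cO_{\cH\cap L^\infty}(\ell^\mu)$.
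\item[(iii)] If $z^{(i)}(0)=0$ for $i<j$, then
\[
\|\p_t^j(\cG-\cG_0)(z\delta_0)(t)\|_{H^2}\lesssim_\nu\sum_{i\le j}\sup_{[t,0)}|z^{(i)}| .
\]
\end{enumerate}
Statements (i) and (ii) also hold for $\cG_0$.
\end{lemma}
\begin{proof}
(i) The time derivatives of $F$ vanish at $t=0$. The energy estimate then gives $\|\p_t^jq\|_{H^\sigma}\lessapprox\ell^\mu$. The spatial bounds follow inductively, at fixed $t$, from $Aq=iq_t+Vq+F$.

(ii) Apply (i) with $\sigma=-1$. We get $A\cR F=iq_t+Vq=\cO_{L^2}(\ell^\mu)$. The low frequencies are controlled by $P_1\cR F=P_1q-A^{-1}P_1F$. Finally, we use
\[
\|g\|_\infty\lesssim|\log\ell|^{1/2}\|g\|_\cH+\|\ell\nabla g\|_\cH .
\]

(iii) The kernel $e^{-i\tau A}\delta_0$ is homogeneous of degree $-2$ in $(\tau,x)$ and is smooth for $|x|>2|\tau|$. By \eqref{V}, the stated bound holds for $V\cG_0(z\delta_0)$. The energy estimate in $H^2$ concludes the proof.
\end{proof}

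\subsection{The law for $z$}
Define
\[
k_N(\tau)=(2\pi)^{-2}\int\chi(\xi/N)\,e^{-i\tau a(\xi)}a(\xi)^{-1}d\xi=Nk_1(N\tau).
\]
Polar coordinates give $|k_1^{(j)}(\tau)|\lesssim\langle\tau\rangle^{-1-j}$. Hence $\int_{-1}^0|k_N|\le C_0\log N$ for $N\geq 2$. We write $k_N*g(t)=\int_t^0k_N(t-\tau)g(\tau)\,d\tau$.

Fix $\theta\in(0,1/20]$ with $C_0\theta\le\kappa/10$. With $N=\ell(t)^{-\theta}$, put
\[
\cV(z)=b+i\varkappa(\lambda N)\dot z+k_N*\dot z+\mathcal Tz .
\]
We call $z$ \emph{admissible} if $z=\cO(\ell^{1/2})$ and
\[
|\dot z-\dot z_*|\le\tfrac12|\dot z_*|,\qquad\text{where }\ \dot z_*=\frac{ib_0|t|^{\nu-1}}{\kappa\log(1/\ell)} .
\]
This is a convex condition, and it implies
\begin{equation}\label{adm}
|z|\sim_\nu\frac{|t|^\nu}{|\log|t||},\qquad\Big|\frac{\dot z}z\Big|\le4\beta,\qquad C_0\log N\le\tfrac18\varkappa(\lambda N).
\end{equation}

A triple $X=(z,y,\psi)$, with $y$ real, is admissible if $z$ is admissible, $y=\cO(\ell)$ and $\psi=\cO_{\dot H^{1/2}}(\ell)$. Two triples are \emph{$\mu'$-close} if the differences of their components obey these three size bounds with an extra factor $\ell^{\mu'}$.

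An expression in $X$ has \emph{order} $\mu$ in $E$ if it is $\cO_E(\ell^\mu)$ for admissible $X$, and if its values at $\mu'$-close admissible triples differ by $\cO_E(\ell^{\mu+\mu'})$. All expressions below are multilinear in smooth functions of $X$. Differentiation along the segment joining two triples improves the bound on one factor by $\ell^{\mu'}$, so we only display the size estimates.

\begin{lemma}\label{lem:V}
(i) Let $r_0=\cR AW_z$. Then $r_0$ has order $1/2$ in $\cH\cap L^\infty$. For constant $\zeta$, the expression
\[
(B+r_0,AK\zeta)-(\cV(z),\zeta)
\]
has order $1/2+\theta$.

(ii) For every $g=\cO(\ell^{1/2+\theta})$ there is an admissible $z$ with $\cV(z)=g$. If two such right sides differ by $\cO(\ell^\mu)$, then so do the solutions.
\end{lemma}
\begin{proof}
(i) We have $AW_z=\cO_{\cH^*}(\ell^{1/2})$, so Lemma \ref{lem:G} gives the first claim. By \eqref{K4}, $(B,AK\zeta)=(b,\zeta)+\cO(\ell^{3/4})$.

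Split $r_0=r_a+r_b$, where $r_a=\cG_0AW_z-W_z$. Integration by parts in time gives
\[
r_a=\int_t^0e^{-i(t-\tau)A}\p_\tau W_z\,d\tau=iA^{-1}K\dot z-A^{-2}\cG_0\p_t^2AW_z .
\]
The second formula and \eqref{varkappa} yield
\[
((1-P_N)r_a,AK\zeta)=\varkappa(\lambda N)(i\dot z,\zeta)+\cO(\ell^{1/2}N^{-1}).
\]
The first formula and the H\"older continuity of $(\xi\cdot\nabla)^j\Phi$ yield
\[
(P_Nr_a,AK\zeta)=(k_N*\dot z,\zeta)+\cO\big(\ell^{1/2}N(\ell N)^{3/4}\big).
\]

Next, $V(W_z+r_a)=\cO_{H^1}(\ell^{1/2})$ by \eqref{decay}. Hence $r_b=\cG V(W_z+r_a)=\cO_{H^2}(\ell^{1/2})$, and
\[
(r_b,AK\zeta)=(r_b(t,0),\zeta)+\cO(\ell^{5/4}).
\]
By \eqref{K4} and Lemma \ref{lem:G}, the function $r_b-(\cG-\cG_0)(z\delta_0)$ and its time derivatives are $\lessapprox\ell^{5/4}$ in $L^2$ and $\lessapprox\ell^{1/2}$ in $H^2$. Interpolation gives $r_b(t,0)=\mathcal Tz+\cO(\ell^{7/8})$. This proves (i).

(ii) Write the equation as
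\[
\dot z=\frac{i}{\varkappa(|z|^2N)}\big(b-g+k_N*\dot z+\mathcal Tz\big),\qquad z(0)=0 .
\]
Consider the ball $|\dot z-\dot z_*|\le|\dot z_*|/2$, with the norm $\sup|\dot z/\dot z_*|$. On it,
\[
\varkappa=(1-\theta+o(1))\kappa\log(1/\ell),\qquad\frac{i(b-g)}{\varkappa}=\frac{1+o(1)}{1-\theta}\dot z_* .
\]
By \eqref{adm}, the convolution term has norm at most $1/8$. The operator $\mathcal T$ and the dependence of $\varkappa$ on $z$ contribute $o(1)$ to the Lipschitz constant. So the right side is a contraction of the ball.

Suppose that $|z^{(i)}|\lessapprox\ell^{1/2}$ for $i\le j$, where $j\ge1$. Differentiate the equation $j$ times. If the last derivative is placed on the smooth kernel $k_N$, we see that $z^{(j+1)}$ exists and is $\lessapprox N\ell^{1/2}$. In particular it is bounded near $0$. If instead the derivative is placed on $z$, we get
\[
\varkappa\,|z^{(j+1)}(t)|\le C_0\log N\sup_{[t,0)}|z^{(j+1)}|+|t|^{-C}\ell^{1/2}.
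\]
The supremum can be absorbed by \eqref{adm}. Thus $z$ is admissible.

The same argument applies to the difference $\tilde z$ of two solutions. The only new term that has to be absorbed is $O(\beta|\tilde z|)=O(\nu\sup_{[t,0)}|\dot{\tilde z}|)$, and $\nu=o(\varkappa)$ as $t\to0$.
\end{proof}

\subsection{Construction of the profile}
We let the frame drift by a further amount $y(t)$ in the $x_1$ direction. The function $B^y=B(t,x_1+y,x_2)$ solves the equation in the new frame, and $B^y-B=\cO_{H^k}(\ell)$ for each $k$.

\begin{lemma}[Approximate blowup profile]\label{lem:app}
For every $n$ there is an admissible triple $(z,y,\psi)$ such that
\[
U=B^y+q,\qquad q=\cG A(W_z+\psi),
\]
satisfies
\begin{equation}\label{res}
\Psi:=AU+i\dot y\p_1U-f(U)-iU_t=\cO_*(\ell^n).
\end{equation}
\end{lemma}
\begin{proof}
\textbf{Step 1. Expansion of the error.} For any admissible triple we have $q=W_z+\psi+r_0+r_1$, where $r_1=\cR A\psi$. By Lemma \ref{lem:G}, $r_1$ has order $1$ in $\cH\cap L^\infty$, and $q$ has order $1/2$ in $L^2$. We shall use the bounds
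\[
\|\omega^2\|_{4/3}+\|\omega\|_4\lessapprox\ell^{-1/2},\qquad\|\omega B\|_2+\|\omega^2B\|_{4/3}\lessapprox1,\qquad\|\omega r_0\|_2\lessapprox\ell^{1/2}.
\]
The bound on $\omega^2B$ holds because $|B|\lessapprox\ell^{1/2}$ for $|x|\le|t|$.

By the definition of $\cG$,
\begin{align*}
\Psi&=A(W_z+\psi)+Vq+i\dot y\p_1q-f(U)+f(B^y)\\
&=L_z\psi+i\dot y\p_1W_z-S(z)-\cN(X),
\end{align*}
where
\[
S=f(B+W_z+r_0)-f(B)-f'(B)(W_z+r_0)-f(W_z).
\]
Apart from $f'(W_z)(B+r_0)$, the monomials in $S$ are, up to conjugation, $W_zr_0B$, $r_0^2B$, $W_zr_0^2$ and $r_0^3$. By H\"older's inequality, $S$ has order $1$ in $L^{4/3}$. The pairings of these four monomials with $K$ also have order $1$.

The remainder $\cN$ consists of the following terms:
\begin{itemize}
\item $(f'(B^y)-V)q$, $\ \dot y\p_1(q-W_z)$, and monomials $(B^y-B)q^2$;
\item $f'(W_z)r_1$;
\item $\psi$ or $r_1$ multiplied by a quadratic monomial other than $W_z^2$ and $B^2$. Each such monomial has order $1/2$ in $L^2$.
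\end{itemize}
Thus $\cN$ has order $3/2$ in $\dot H^{-1/2}$. Since $f'(W_z)K=AK$, Lemma \ref{lem:V}(i) gives
\begin{equation}\label{solv}
(S+\cN,K\zeta)=(\cV(z)-\cV_1(X),\zeta),
\end{equation}
where $\cV_1$ has order $1/2+\theta$.

\textbf{Step 2. The momentum.} Let $\mathcal Q=f(U)-f(B^y)-f'(B^y)q$, and define
\[
\cM(X)=\tfrac12(i\p_1q,q)-\tfrac12(i\p_1W,W)-\int_t^0(\mathcal Q,\p_1B^y)\,d\tau .
\]
Translation invariance gives $(f(U)-f(B^y),\p_1q)=-(\mathcal Q,\p_1B^y)$. Hence
\begin{equation}\label{Mdot}
\dot\cM=(\Psi,\p_1q).
\end{equation}
Note that $\p_1W_z$ and $\mathcal Q$ have order $1/2$ in $\cH^*$. By \eqref{K4} and Lemma \ref{lem:B}, $(f(W_z),\p_1B)$ has order $1$. Therefore $\cM_0(z):=\cM(z,0,0)$ has order $1$. Also, $\mathcal Q-f(W_z)-S-f'(W_z)\psi$ has order $3/2$ in $\dot H^{-1/2}$, and $f'(W_z)\psi$ has order $3/2$ in $L^1$. It follows that
\[
\cM=(i\p_1W_z,\psi)+\cM_0(z)+\cM_1(X),
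\]
where $\cM_1$ has order $3/2$.

\textbf{Step 3. Iteration.} Let $X_0=(z_0,0,0)$, where $\cV(z_0)=0$. Given $X_j$, we define $X_{j+1}=(z,y,\psi)$ as follows. First solve $\cV(z)=\cV_1(X_j)$. Then find $\psi$, $\dot y$ and $k\in\mathcal K_z$ such that
\begin{equation}\label{border}
\begin{cases}
L_z\psi+i\dot y\p_1W_z+Ak=S(z)+\cN(X_j),\\
(i\p_1W_z,\psi)=-\cM_0(z)-\cM_1(X_j),\qquad\psi\perp A\mathcal K_z ,
\end{cases}
\end{equation}
and put $y(0)=0$.

System \eqref{border} is Fredholm of index zero. In the homogeneous case, pairing with $k$ gives $k=0$ by \eqref{mom0}. Pairing with $\psi$ then gives $\psi=0$ by \eqref{coer}, and so $\dot y=0$. Thus the system is invertible, uniformly in $z$ by scaling. Time derivatives of the solution are bounded by differentiating the system. The derivatives $\ell\p_x$ are bounded by the ellipticity of $A$. Hence $X_{j+1}$ is admissible.

By Lemma \ref{lem:V}(ii) and the orders of $\cV_1$, $\cN$ and $\cM_1$, each step improves closeness by $\theta$. So $X_{j+1}$ and $X_j$ are $j\theta$-close. For $X=X_{j+1}$, equations \eqref{solv}--\eqref{border} now give
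\[
\Psi+Ak=\cO_*(\ell^{j\theta}),\qquad(\Psi,K\zeta)=\cO(\ell^{j\theta}),\qquad(\Psi,\p_1q)=\cO(\ell^{j\theta}).
\]
Since $\lambda\p_1(q-W_z)=\cO_{\dot H^{1/2}}(\ell^{1/2})$, the last two relations force $Ak=\cO_*(\ell^{j\theta})$. It remains to take $j\ge n/\theta$.
\end{proof}

Write $U=W_z+g$, so that $g=B^y+\psi+r$ with $r=\cO_{\cH\cap L^\infty}(\ell^{1/2})$. For later use we record that
\begin{equation}\label{g}
g-B=\cO_{\dot H^{1/2}\cap L^\infty}(\ell^{1/2}),\quad\omega(g-B)=\cO_{L^2}(\ell^{1/2}),\quad\omega^2g=\cO_{L^{4/3}}(1).
\end{equation}
In particular $\|g\|+\|g_t\|+\|g\|_\infty\lesssim\delta$ and $\|U_t\|\lesssim\beta$. Also, $\|\omega g\|_2^2\lesssim\log(1/\lambda)\le\beta$.

\section{Modulation Estimates}
Fix $n\ge5$ and put $L_U=A+i\dot y\p_1-f'(U)$. Let $m\ge3$ and $t_1<0$. In Sections 4--6 we consider, for $t\le t_1$, the linear problem
\begin{equation}\label{lin}
iw_t=L_Uw+e,\qquad w(t_1)=0,\qquad\|e(t)\|_{H^s}\le\ell^{m+2}.
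\end{equation}
All estimates are uniform in $t_1$.

\subsection{Geometrical decomposition}
Since $\|\lambda\p_1g\|\to0$, there is a unique decomposition
\[
w=\alpha\,\p_1U+K\zeta+h,\qquad\alpha\in\R,\quad\zeta\in\C,\quad h\perp A\mathcal K_z .
\]
Differentiating \eqref{res} gives $L_U\p_1U=i\p_1U_t+\p_1\Psi$. Therefore
\begin{equation}\label{heq}
ih_t=L_Uh+\Gamma\zeta-iK\dot\zeta-i\dot\alpha\,\p_1U+\tilde e,
\end{equation}
where
\[
\Gamma\zeta=L_UK\zeta-iK'(\dot z,\zeta),\qquad\tilde e=e+\alpha\p_1\Psi .
\]

\begin{lemma}\label{lem:op}
Write $L_U=L_z-f'(B)+Z$. Then $Z=\cO(\ell^{1/2})$ as an operator from $\dot H^{1/2}$ to $\dot H^{-1/2}$. We also have $ZK=\cO_*(\ell^{1/2})$ and $\Gamma=\cO_*(1)$. The coefficients of the forms $(\Gamma\zeta,K\zeta')$ and $(i\p_1U,K\zeta)$ are $\cO(1)$. Finally,
\begin{equation}\label{sharp}
|(\Gamma\zeta,K\zeta')|\lesssim\beta|\zeta||\zeta'| .
\end{equation}
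\end{lemma}
\begin{proof}
The operator $Z$ consists of $i\dot y\p_1$ and of potentials of the types $W_zg$ and $(g-B)(g+B)$. The bounds on $Z$, $ZK$, $\Gamma$ and $(\Gamma\zeta,K\zeta')$ thus follow from \eqref{K1}, \eqref{K2}, \eqref{g} and H\"older's inequality. By \eqref{mom0}, $(i\p_1U,K\zeta)=(i\p_1g,K\zeta)$. This is $\cO(1)$ by \eqref{g} and because $K=\cO_{L^2+\dot H^{1/2}}(1)$.

In \eqref{sharp} no loss $|t|^{-C}$ is allowed, so we argue more carefully. Take $|\zeta|=|\zeta'|=1$ and write $K'=K'(\zeta,\zeta')$. The term $iK'(\dot z,\zeta)$ contributes $O(\beta)$ by \eqref{K2}. Next, $L_zK'=f''(W_z)(K\zeta,K\zeta')$, and so
\[
(L_UK\zeta,K\zeta')=\dot y(i\p_1K\zeta,K\zeta')-(L_zg,K')+O(\|\omega g\|_2^2).
\]
Equation \eqref{res} can be written as
\[
L_zg=iK\dot z+ig_t-i\dot y\p_1W_z-i\dot y\p_1g+O(|W_z||g|^2)+f(g)+\Psi .
\]
We pair this with $K'$. By \eqref{mom0}, the third term cancels $\dot y(i\p_1K\zeta,K\zeta')$. The first term gives $O(\beta)$, and the quadratic term gives $O(\|\omega g\|_2^2)$. The terms $g_t$, $\dot y\p_1B$ and $f(g)$ are bounded in $\dot H^{1/2}$, while $\|K'\|_*\lesssim1$. Finally, $\dot y\p_1(g-B)$ and $\Psi$ are $o(\lambda)$ in $\dot H^{-1/2}$, while $\|K'\|\lesssim\lambda^{-1}$.
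\end{proof}

\subsection{Estimates for the parameters}
We assume that the following bootstrap bounds hold on an interval ending at $t_1$:
\begin{equation}\label{boot}
\|h\|\le\ell^m,\qquad|\alpha|\le\ell^m,\qquad|\zeta|\le\ell^{m+\theta/4}.
\end{equation}
They imply $\|\tilde e\|\lesssim\ell^{m+2}$ and $\|\Gamma\zeta\|_*=o(\ell^m)$.

\begin{lemma}\label{lem:mod}
Under \eqref{boot}, we have
\begin{equation}\label{mod1}
|\dot\alpha|+\lambda^{1/2}|\dot\zeta|\lesssim\ell^m,\qquad|\alpha|\le\tfrac12\ell^m,\qquad|\zeta|\le\tfrac12\ell^{m+\theta/4}.
\end{equation}
Moreover, there is $C_1\ge2$ such that
\begin{equation}\label{mod2}
|\zeta(t+d)-\zeta(t)|\lesssim\frac{d^{1/2}\ell^m}{\log(d/\lambda)}
\end{equation}
whenever $C_1\lambda\le d\le2\ell^{\theta/2}$ and $t+d\le t_1$.
\end{lemma}
\begin{proof}
\textbf{Step 1. Rough bounds.} Let $k$ run through a normalized basis of $\mathcal K_z$ obtained by scaling and phase change. Then $\|Ak\|\lesssim\lambda^{-1}$ and $\|\p_tk\|\lesssim\beta$. Differentiating $(h,Ak)=0$ and using \eqref{heq}, we get
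\[
\|K\dot\zeta+\dot\alpha\,\p_1U\|\lesssim\lambda^{-1}\ell^m .
\]
This is the first bound in \eqref{mod1}. The second follows by integration.

\textbf{Step 2. A truncated symplectic pairing.} Fix a constant $N$ with $1\le N\le1/\lambda$, and a constant $\zeta'$ of modulus one. Pairing \eqref{heq} with $K^>\zeta'$ gives
\begin{equation}\label{pair}
\frac d{dt}(ih,K^>\zeta')+\varkappa(\lambda N)(i\dot\zeta,\zeta')=-(L_zh,K^<\zeta')+(\Gamma\zeta,K^>\zeta')+J,
\end{equation}
where
\[
J=(ih,\p_tK^>\zeta')+((Z-f'(B))h+\tilde e-i\dot\alpha\p_1U,\,K^>\zeta').
\]
By \eqref{mom0}, $(i\p_1U,K^>)=(i\p_1g,K^>)-(i\p_1W_z,K^<)$. Here the part $B^y$ of $g$ contributes $O(N^{-1/2})$. The parts $\psi$ and $r$ contribute $\lessapprox\ell^{1/2}$, and the last term is $O(\lambda^{1/2}N)$. Together with \eqref{K3} and Lemma \ref{lem:op}, this gives
\begin{equation}\label{J}
|(ih,K^>\zeta')|\lesssim N^{-1/2}\ell^m,\qquad|J|\lessapprox(N^{-1/2}+N\ell^{1/2})\ell^m .
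\end{equation}

\textbf{Step 3. Modulus of continuity.} Take $N=1/d$. Since $N\gtrsim\ell^{-\theta/2}$, the right side of \eqref{pair} is $O(N^{1/2}\ell^m)$. For the terms of $J$ that carry the factor $N\ell^{1/2}$ in \eqref{J}, we use here the direct bound $\|K^<\|\lesssim N^{1/2}$ instead.

Integrate over $[t,t+d]$. Since $|\dot\varkappa|\lesssim\beta$, an integration by parts gives
\[
\varkappa(\lambda/d)\,|\zeta(t+d)-\zeta(t)|\lesssim d^{1/2}\ell^m+\beta d\,\ell^{m+\theta/4}.
\]
For $C_1$ large, this is \eqref{mod2}.

\textbf{Step 4. Law for $\zeta$.} Fix a time $t$, and freeze $N=\ell(t)^{-\theta}$. In this step the variable time is $\tau\in[t,t_1]$, and error terms are written with $\ell=\ell(t)\ge\ell(\tau)$. By \eqref{K3} and \eqref{K4},
\[
|(L_zh,K^<\zeta')-(P_Nh(\tau,0),\zeta')|\lessapprox N^2\ell^{m+1/2}.
\]

To compute $P_Nh(\tau,0)$, extend $w$, $\zeta$ and $e$ by zero after $t_1$. Then $w=\cG H$, where
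\[
H=(f'(U)-V-i\dot y\p_1)w-e .
\]
We claim that
\begin{equation}\label{H}
\|H-\zeta\delta_0\|_{H^{-3}}\lessapprox\ell^{m+1/2}.
\end{equation}
Indeed, $f'(W_z)K\zeta=AK\zeta$ is handled by \eqref{K4}, and $\|f'(W_z)h\|_1\lesssim\lambda^{1/2}\|h\|$. The coefficients of $f'(U)-f'(W_z)-V$ are $\lessapprox\ell^{1/2}$ in $L^2$, while $K\zeta+h$ is $\lessapprox\ell^m$ in $L^2+L^4$. For the component $\alpha\p_1U$, we write
\[
(f'(U)-V)\p_1U=\p_1(f(U)-f(B^y))+(f'(B^y)-V)\p_1B^y-V\p_1q .
\]
This is $\lessapprox\ell^{1/2}$ in $H^{-3}$. The terms with $\dot y$ and $e$ are smaller, so \eqref{H} holds.

By \eqref{H} and Lemma \ref{lem:G}(iii),
\[
|P_N(w-\cG_0(\zeta\delta_0))(\tau,0)|\le C_\nu\ell^{m+\theta/4}+|t|^{-C}N^4\ell^{m+1/2}.
\]
An integration by parts gives
\[
P_N(\cG_0-A^{-1})(\zeta\delta_0)(\tau,0)=k_N*\dot\zeta .
\]
By \eqref{K4}, we may replace $A^{-1}(\zeta\delta_0)$ here by $K\zeta$, at the cost $N^3\lambda^{3/4}|\zeta|$. Lemma \ref{lem:B} and the $L^2$ bound on $q$ give $|P_N\p_1U(\tau,0)|\lessapprox N^{-1}+N^2\ell^{1/2}$. Altogether,
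\[
P_Nh(\tau,0)=k_N*\dot\zeta+O_\nu(\ell^{m+\theta/4}).
\]

Next, $|(\Gamma\zeta,K^>\zeta')|\lesssim\beta|\zeta|$. This follows from \eqref{sharp}, because $|(f'(B)K,K^<)|\lesssim\log(1/\lambda)$, $(ZK,K^<)=o(1)$ and $|\dot z|\|K'\|_*\|K^<\|=o(1)$. Hence \eqref{pair} and \eqref{J} give
\[
\frac d{d\tau}\Big[(i\varkappa\zeta+k_N*\zeta,\zeta')+(ih,K^>\zeta')\Big]=O(\beta(\tau)|\zeta(\tau)|)+O_\nu(\ell^{m+\theta/4}).
\]
The bracket vanishes at $t_1$. Integrating over $[t,t_1]$, we obtain
\[
\varkappa(\lambda(t)N)\,|\zeta(t)|\le(C_0\log N+C_\nu)\,\ell^{m+\theta/4}.
\]
Since $\varkappa\to\infty$ as $t\to0$, \eqref{adm} gives the last bound in \eqref{mod1}.
\end{proof}

\section{Refined Energy Bounds}
Define
\[
\mathcal F=\tfrac12(L_Uh,h)+(\Gamma\zeta,h).
\]

\begin{lemma}\label{lem:en}
Under \eqref{boot},
\[
|\mathcal F(t)|\le\Big(\frac Cm+o(1)\Big)\ell(t)^{2m},
\]
where $C$ depends only on $v$.
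\end{lemma}
\begin{proof}
\textbf{Step 1. The energy identity.} Let $G=L_Uh+\Gamma\zeta$. Then \eqref{heq} reads
\[
h_t=-iG-K\dot\zeta-\dot\alpha\p_1U-i\tilde e .
\]
Since $(G,iG)=0$, we find
\[
\dot{\mathcal F}=\tfrac12(\dot L_Uh,h)+(\dot\Gamma\zeta,h)-(iK'(\dot z,\dot\zeta),h)-\dot\alpha(G,\p_1U)-(G,i\tilde e)-(\Gamma\zeta,K\dot\zeta).
\]
The first term is $O(\beta\ell^{2m})$, because $\|U_t\|\lesssim\beta$. So is the third, by \eqref{K2} and \eqref{mod1}. The second and the fifth are $o(\ell^{2m})$. For the fourth we compute
\[
(G,\p_1U)=(h,i\p_1U_t)+\big[\p_t(K\,\cdot\,,i\p_1U)\big]\zeta+(h+K\zeta,\p_1\Psi).
\]
By Lemma \ref{lem:op}, this is $O(\beta\ell^m)$. Therefore
\[
\dot{\mathcal F}=-(\Gamma\zeta,K\dot\zeta)+O(\beta\ell^{2m}).
\]
Since $\int_t^0\beta\ell^{2m}=\ell(t)^{2m}/(4m)$, it remains to integrate $(\Gamma\zeta,K\dot\zeta)$. The pointwise bound on $\dot\zeta$ is too weak for this.

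\textbf{Step 2. The area term.} The symmetric part of the form $(\Gamma\,\cdot,K\,\cdot)$ can be integrated by parts in time. Its contribution is $\lessapprox\ell^{2m+\theta/2}$. The antisymmetric part is $c(t)(i\zeta,\dot\zeta)$, with $|c|\lesssim\beta$ and $|\dot c|\lessapprox1$. We treat it by dyadic bisection, as in the construction of Young's integral \cite{Y}.

For an interval $I$ with left endpoint $t_I$, put
\[
\mathcal A(I)=\int_I\big(i(\zeta-\zeta(t_I)),\dot\zeta\big)\,d\tau .
\]
Let $|I|\le\ell(t_I)^{\theta/2}$. Then $\lambda$, $\beta$ and $\ell^m$ vary on $I$ only by a factor $1+o(1)$. If $I_1,I_2$ are the halves of $I$, and $\Delta_1,\Delta_2$ are the increments of $\zeta$ on them, then
\[
\mathcal A(I)=\mathcal A(I_1)+\mathcal A(I_2)+(i\Delta_1,\Delta_2).
\]
We bisect until the length is at most $4C_1\lambda$. On intervals $I'$ of that length, \eqref{mod1} gives $|\mathcal A(I')|\lesssim|I'|\ell^{2m}$. By \eqref{mod2}, the generation of length $d$ contributes $O(|I|\ell^{2m}\log^{-2}(d/\lambda))$. Since $\sum j^{-2}<\infty$, we conclude that
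\[
|\mathcal A(I)|\lesssim|I|\,\ell^{2m}.
\]

We also have $|\zeta|^2\le\ell^{\theta/2}\ell^{2m}$. So the primitive of $(i\zeta,\dot\zeta)$ that vanishes at $t_I$ is $O(\ell^{\theta/2}\ell^{2m})$ on $I$. An integration by parts gives
\[
\Big|\int_Ic\,(i\zeta,\dot\zeta)\,d\tau\Big|\lesssim\beta\,\ell^{\theta/2}\ell^{2m}.
\]
Finally, cover $[t,t_1]$ by consecutive intervals of length $\ell(t_I)^{\theta/2}$, the last one being truncated at $t_1$. Summing gives the bound $C\int_t^0\beta\ell^{2m}$, which proves the lemma.
\end{proof}

\section{Backwards Propagation of Smallness}
\begin{lemma}\label{lem:back}
There are $m_0=m_0(v)$ and $C_s\ge s+2$, independent of $m$, $n$ and $\nu$, with the following property. Let $m\ge m_0$, $n\ge5$, and let $\nu$ be large. Then there is $t_0<0$ such that, for every $t_1\in(t_0,0)$, the solution of \eqref{lin} satisfies
\[
\|w(t)\|_{H^s}\le\ell^{m-C_s}\qquad\text{on }[t_0,t_1].
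\]
\end{lemma}
\begin{proof}
The bounds \eqref{boot} hold near $t_1$. Lemma \ref{lem:mod} improves those on $\alpha$ and $\zeta$. To improve the bound on $h$, we first use the linearized momentum:
\[
\frac d{dt}(iw,\p_1U)=(w,\p_1\Psi)+(e,\p_1U)=O(\ell^{m+1}).
\]
By \eqref{mom0} and Lemma \ref{lem:op}, it follows that
\[
(ih,\p_1W_z)=(iw,\p_1U)-(iK\zeta,\p_1U)-(ih,\p_1g)=O(\delta\ell^m).
\]
On the other hand, $(L_zh,h)=2\mathcal F+O(\delta^2\ell^{2m})$. Hence \eqref{coer} and Lemma \ref{lem:en} give
\[
\|h\|^2\le C\big(m^{-1}+\delta^2+o(1)\big)\ell^{2m},
\]
with $C$ depending only on $v$. This is at most $\frac14\ell^{2m}$ if $m_0$ is large and $\delta$, $|t_0|$ are small. So \eqref{boot} holds on all of $[t_0,t_1]$.

In particular, $\|w\|\lesssim\lambda^{-1}\ell^m$. The inequality
\[
\Big|\frac d{dt}\|w\|_2\Big|\lesssim\|U\|_8^2\|w\|_4+\|e\|_2
\]
then gives $\|w\|_2\le\ell^{m-2}$. By Appendix B, each further derivative costs a fixed power of $1/\ell$. Here and below we take $s$ to be an integer, which is no loss of generality.
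\end{proof}

\section{Existence of Blowup Solutions with Small Energy}
\begin{proof}[Proof of Theorem \ref{thm2}]
We may assume that $\delta$ is small. Choose, in this order, $m\ge\max(m_0,3C_s+3)$, then $n=m+s+4$, then $\nu$ large, and finally $t_0$ close to $0$.

Let $t_j\uparrow0$. In the frame of Lemma \ref{lem:app}, let $U+w_j$ be the solution of the nonlinear equation with $w_j(t_j)=0$. Then $w_j$ solves the equation in \eqref{lin} with
\[
e=\Psi-\big[f(U+w_j)-f(U)-f'(U)w_j\big].
\]
As long as $\|w_j\|_{H^s}\le2\ell^{m-C_s}$, the algebra property gives
\[
\|e\|_{H^s}\lesssim\ell^{n-s-1}+\ell^{2m-3C_s},
\]
and so $\|e\|_{H^s}\le\ell^{m+2}$. Lemma \ref{lem:back} then improves the assumption by a factor two. By continuity and the local theory, $w_j$ exists on $[t_0,t_j]$ and satisfies $\|w_j\|_{H^s}\le\ell^{m-C_s}$ there.

On compact subintervals of $[t_0,0)$, the $w_j$ are bounded in $L^\infty H^s\cap W^{1,\infty}H^{s-1}$. A subsequence converges weakly, and locally uniformly, to a limit $w$. The function $U+w$ solves the equation, and $\|w(t)\|_{H^s}\le\ell^{m-C_s}$. By Duhamel's formula it is continuous in $H^s$. Translating by $x(t)=(vt+y(t),0)$, we obtain a solution $u$ of \eqref{HW}.

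We have $\|q\|_2\to0$ and $B(t)\to u^*$ in $H^s$. By \eqref{g}, $U-W_z-B\to0$ in $\dot H^{1/2}\cap L^\infty$. This gives the two limits in the theorem, and also $\|u(t)\|_\infty\sim|z|^{-1}$. The rates follow from \eqref{adm}. Passing from $W$ back to $W_v$ only multiplies $z$ by a constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For the solution just constructed, $\|u(t)\|_2\le\delta$ and
\[
\limsup_{t\to0}\|u(t)\|\le\|W_v\|+\delta .
\]
By Theorem \ref{thm1}, both bounds are as small as we wish if $v$ is close to $1$ and $\delta$ is small. We take $u_0=u(t)$ with $t$ close to $0$. For the second statement, replace $u_0$ by $\mu^{-1/2}u_0(x/\mu)$ with $\mu$ large.
\end{proof}

\appendix
\section{Decay of the traveling waves}
We prove \eqref{decay}. The Fourier transform maps $e^{ik\vartheta}/|\xi|$ to a multiple of $e^{ik\vartheta}/|x|$, and the modulus of the factor is independent of $k$. Hence the kernel $G_\epsilon$ of $T_\epsilon^2$ is homogeneous of degree $-1$, and it is bounded in $L^2(S^1)$ uniformly in $\epsilon$. So it is bounded in $L^{2,\infty}$. The weak Young inequality gives, uniformly in $\epsilon$,
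\[
\|G_\epsilon*(\phi Y)\|_p\le C_p\|\phi\|_2\|Y\|_p,\qquad2<p<\infty .
\]

Write $|Q_\epsilon|^2=\phi_1+\phi_2$, with $\phi_1\in C_c$ and $\|\phi_2\|_2$ small. Then
\[
Q_\epsilon-G_\epsilon*(\phi_2Q_\epsilon)=G_\epsilon*(\phi_1Q_\epsilon)\in L^4\cap L^p .
\]
A Neumann series shows that $Q_\epsilon\in L^p$ for every $p\in(2,\infty)$. Since $Q_\epsilon\to Q_0$ in $L^4$, the bound for $p=5/2$ is uniform for small $\epsilon$. By interpolation, $Q_\epsilon\to Q_0$ in $L^3$. A residue computation gives
\[
\int f(Q_0)=-\sqrt2\pi i\int\rho^{-2}\neq0 .
\]
So $\int f(W_v)\ne0$ for $v$ close to $1$.

Now fix $v$. The kernel $G$ of $A^{-1}$ is homogeneous of degree $-1$ and smooth away from $0$. We treat $Y=\p^\alpha\Lambda^jW_v$ by induction on $|\alpha|+j$. We have $Y\in\dot H^{1/2}$: this was shown in Section 2 for $\alpha=0$, and it follows from ellipticity and the induction hypothesis otherwise. Moreover, $Y=G*F$, where $F$ is the sum of a term bounded by $C\langle x\rangle^{-3}$ and a term that is real-linear in $Y$ with coefficients $O(|W_v|^2)$.

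The argument above gives $Y\in L^p$ for all $p\in(2,\infty)$. Hence $F\in L^1\cap L^3$, and $Y$ is bounded. Let $\mathsf M(R)=\sup_{|x|\ge R}|Y|$, and split the convolution at $|x'|=|x|/2$. Since $|W_v|^2\in L^{3/2}\cap L^3$, we get, for large $R$,
\[
\mathsf M(R)\le CR^{-1}+\tfrac14\mathsf M(R/2).
\]
Therefore $|Y|\lesssim\langle x\rangle^{-1}$.

Once this is known for all $\alpha$ and $j$, we have $|F|+|\nabla F|\lesssim\langle x\rangle^{-3}$. Use the same splitting, with a smooth cutoff. Put the derivative on $G$ in the inner part and on $F$ in the outer part. This gives $|\nabla Y|\lesssim\langle x\rangle^{-2}$.

\section{Higher derivatives}
Let $w$ solve \eqref{lin}, and let $1\le k\le s$. We show that
\begin{equation}\label{high}
\|w(t)\|_{H^k}\le\sup_{\tau\in[t,t_1]}\ell(\tau)^{-C}\big(\|w(\tau)\|_{H^{k-1}}+\|e(\tau)\|_{H^k}\big),
\end{equation}
where $C$ depends only on $k$.

The norms of $U$ and $U_t$ in a fixed Sobolev space are bounded by $\ell^{-C}$. Let $\mathsf R$ denote any quantity of the form $\ell^{-C}(\|w\|_{H^{k-1}}+\|e\|_{H^k})$. Put $\mathcal P=i\p_t-A-i\dot y\p_1$, and let $w_k$ be a spatial derivative of $w$ of order $k$. Then
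\[
\mathcal Pw_k=-2|U|^2w_k-U^2\bar w_k+O_{L^2}(\mathsf R),\qquad\mathcal P\bar w_k=-2D\bar w_k+O_{H^{-1}}(\mathsf R).
\]
Let $\varrho=\frac12\langle D\rangle^{-1}(U^2\bar w_k)$, so that $\|\varrho\|_2\le\mathsf R$. Since $||\xi|-|\xi'||\le|\xi-\xi'|$, the commutator $[D,U^2]$ is bounded on $H^{-1}$ by $C\|U^2\|_{H^4}$. Therefore $\mathcal P\varrho=-U^2\bar w_k+O_{L^2}(\mathsf R)$, and
\[
\mathcal P(w_k-\varrho)=-2|U|^2(w_k-\varrho)+O_{L^2}(\mathsf R).
\]
The potential in this equation is real, so $\big|\frac d{dt}\|w_k-\varrho\|_2\big|\le\mathsf R$. Integrating from $t_1$ proves \eqref{high}.

\begin{thebibliography}{99}
\bibitem{BGLV} J. Bellazzini, V. Georgiev, E. Lenzmann and N. Visciglia, \emph{On traveling solitary waves and absence of small data scattering for nonlinear half-wave equations}, Comm. Math. Phys. 372 (2019).
\bibitem{C1} X. Chen, \emph{Infinite cascades for the cubic nonlinear half-wave equation on the line}, arXiv:2609.27813.
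\bibitem{C2} X. Chen, \emph{Infinite cascades for the defocusing cubic half-wave equation on the torus}, arXiv:2609.24930.
\bibitem{DPW} J. D\'avila, M. del Pino and J. Wei, \emph{Singularity formation for the two-dimensional harmonic map flow into $S^2$}, Invent. Math. 219 (2020).
\bibitem{GL} V. Georgiev and Y. Li, \emph{Nondispersive solutions to the mass critical half-wave equation in two dimensions}, arXiv:2007.15370.
\bibitem{GG} P. G\'erard and S. Grellier, \emph{The cubic Szeg\H{o} equation}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010).
\bibitem{GLPR} P. G\'erard, E. Lenzmann, O. Pocovnicu and P. Rapha\"el, \emph{A two-soliton with transient turbulent regime for the cubic half-wave equation on the real line}, Ann. PDE 4 (2018).
\bibitem{JLR} J. Jendrej, A. Lawrie and C. Rodriguez, \emph{Dynamics of bubbling wave maps with prescribed radiation}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
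\bibitem{KM} C. Kenig and F. Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation}, Acta Math. 201 (2008).
\bibitem{KKP} T. Kim, S. Kwon and J. Park, \emph{A log-log upper bound on blow-up rates for the mass-critical half-wave equation}, arXiv:2607.28192.
\bibitem{KLR} J. Krieger, E. Lenzmann and P. Rapha\"el, \emph{Nondispersive solutions to the $L^2$-critical half-wave equation}, Arch. Ration. Mech. Anal. 209 (2013).
\bibitem{KST} J. Krieger, W. Schlag and D. Tataru, \emph{Renormalization and blow up for charge one equivariant critical wave maps}, Invent. Math. 171 (2008).
\bibitem{M} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. 129 (1990).
\bibitem{Park} J. Park, \emph{Finite-time blow-up for the mass-critical half-wave equation with negative energy}, arXiv:2607.28194.
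\bibitem{Po} O. Pocovnicu, \emph{Traveling waves for the cubic Szeg\H{o} equation on the real line}, Anal. PDE 4 (2011).
\bibitem{Y} L. C. Young, \emph{An inequality of the H\"older type, connected with Stieltjes integration}, Acta Math. 67 (1936).
\end{thebibliography}
\end{document}
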